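# A real-analytic trapping obstacle with a logarithmic resonance-free region

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the scattering resonances of the Dirichlet Laplacian outside a compact obstacle in $\mathbb R^d$, $d\ge3$. If no ray is trapped, then a logarithmic neighbourhood of the real axis is free of resonances. Petkov and Stoyanov conjectured a converse: singularities of the scattering kernel at arbitrarily large sojourn times force resonances into every such neighbourhood.

We show that this conjecture is false in every odd dimension $d\geq3$. For every $d\ge3$ we construct connected trapping obstacles, with real-analytic boundary, that have no resonances in $\{\operatorname{Re}\lambda\ge k_0,\ \operatorname{Im}\lambda\ge-c\log\operatorname{Re}\lambda\}$. For odd $d$, they can be chosen to have the singularities required in the conjecture.

The proof combines a complex scaling that acts essentially in one Cartesian direction with an expansion of a fixed power of the propagator over words.

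## 1 Introduction

### 1.1 Informal description of the problem

Let $\mathcal O\subset\mathbb R^d$ be compact, with smooth boundary and connected complement $\Omega$. The Dirichlet resolvent $(-\Delta-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $\operatorname{Im}\lambda>0$ to $\operatorname{Re}\lambda>0$, and to $\mathbb C$ if $d$ is odd. Its poles are the *resonances*. A *ray* is a generalised bicharacteristic in the sense of [MS], and $\mathcal O$ is *trapping* if some ray is bounded.

A nontrapping obstacle has only finitely many resonances in each region $\{\operatorname{Re}\lambda\ge1,\ \operatorname{Im}\lambda\ge-c\log\operatorname{Re}\lambda\}$; see [MS] and [DZ, §4.6]. We ask whether a resonance-free region of this shape rules out trapping.

### 1.2 Context: resonances generated by trapped rays

Lax and Phillips [LP] conjectured that trapping produces resonances converging to the real axis. Ikawa [I1] disproved this, and then conjectured that trapping produces infinitely many resonances in some strip [I2]. For several strictly convex bodies satisfying a no-eclipse condition, this was proved for small bodies [I2, St] and for analytic ones [CP]; see also [Pe].

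Petkov and Stoyanov proposed a much weaker conclusion. Let $d$ be odd, and let $s(t,\theta,\omega)$ be the scattering kernel, i.e., the Fourier transform in $\lambda$ of the normalised scattering amplitude. The obstacle has *property (S)* if there are directions $\theta_m,\omega_m$ and times $T_m\to\infty$ such that $-T_m\in\operatorname{sing\,supp}s(\cdot,\theta_m,\omega_m)$. They proved (S) for trapping obstacles under mild nondegeneracy conditions [PS, §3].

**Conjecture** ([PS, §4]). *If (S) holds then, for all $c,C>0$, there is a resonance in*
$$U_{c,C}:=\{\lambda: 0\ge\operatorname{Im}\lambda\ge C-c\log(1+|\lambda|)\}.$$

In support, they showed under the same conditions that the resolvent cannot be both holomorphic and polynomially bounded in $U_{c,C}$. Consequently, a counterexample cannot be obtained from a parametrix with $O(|\lambda|^{-\infty})$ errors alone.

Logarithmic resonance-free regions are known when waves return only by diffraction at corners or cone points [Bu, BW]. To our knowledge, none was known for a smooth trapping obstacle.

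### 1.3 Informal description of the main results

**Theorem (Informal summary of Theorems 1.2–1.4).** *There are real-analytic obstacles that trap a periodic ray, have property (S) when $d$ is odd, and have a logarithmic resonance-free region.*

We make three remarks.

- The trapped ray is a polygon obeying the law of reflection, and it is tangent to the boundary at one point. Nothing is claimed about obstacles whose trapped rays are all transversal.
- A logarithmic region contains every strip, up to a compact set. The obstacles therefore also violate the conjecture of [I2], in the regularity class of [CP].
- We obtain one small constant $c$, and we do not treat $d=2$.

### 1.4 Definition of the obstacles considered in this paper

Write $X=(x,y,z)\in\mathbb R\times\mathbb R\times\mathbb R^{d-2}$ and $z=(z_1,z')$, with dual variables $\Xi=(\xi,\eta,\zeta)$. Let $\nu$ be the unit normal pointing into $\Omega$. Fix $N=10^4$, and define the following points and functions.

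| $j$ | role | $p_j$ | $f_j$ | $a_j$ |
|---|---|---|---|---|
| 1 | concave mirror | $(1,0,0)$ | $1-x^2-y^2$ | $\lvert X-p_1\rvert^{2N}$ |
| 2 | knife edge | $(0,0,0)$ | $x^2+(y+1)^2-1$ | $\lvert X\rvert^{2N}$ |
| 3 | fold mirror | $(-1,0,0)$ | $x+1+y$ | $(x+1-y)^2+\lvert X-p_3\rvert^{2N}$ |
| 4 | end mirror | $(-1,1,0)$ | $1-y$ | $\lvert X-p_4\rvert^{2}$ |

Let $\Gamma$ be the unit-speed trajectory, of period 6, that runs back and forth along the path $[p_1,p_3]\cup[p_3,p_4]$.

**Definition 1.1 (Admissible obstacle).** $\mathcal O$ is *admissible* if, near $\partial\Omega$, we have $\Omega=\{\Phi>0\}$ with $\Phi$ real analytic and $\nabla\Phi\neq0$, and the following hold.

**(A1)** Apart from the four points $p_j$, the path lies in $\Omega$. Near $p_j$,
$$\Phi=f_j+\int_0^{z_1}a_j\,dz_1+O(|X-p_j|^{2N+2}).$$

**(A2)** There is a smooth real vector field $Z$, parallel to the $z_1$-axis on the path and affine for $|X|\ge3$, such that, for some $c>0$,
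$$Z\cdot\nu>0\ \text{ on }\partial\Omega\setminus\{p_1,\dots,p_4\},\qquad DZ\,\Xi\cdot\Xi\ge c|\zeta|^2+c\,1_{|X|\ge3}|\Xi|^2 .$$

### 1.5 Statement of the results

**Theorem 1.2 (Existence and trapped rays).** *For every $d\ge3$ there are connected admissible obstacles. For any admissible obstacle, $\Gamma$ is a ray, and it is the only unit-speed ray that is bounded for all $t\in\mathbb R$.*

**Theorem 1.3 (Logarithmic resonance-free region).** *If $\mathcal O$ is admissible, then there are $c,k_0>0$ such that no resonance satisfies*
$$\operatorname{Re}\lambda\ge k_0,\qquad \operatorname{Im}\lambda\ge-c\log\operatorname{Re}\lambda .$$

**Theorem 1.4 (Singularities of the scattering kernel).** *For every odd $d\ge3$ there is a connected admissible obstacle with property (S).*

For odd $d$ the resonances are discrete in $\mathbb C$ and symmetric under $\lambda\mapsto-\bar\lambda$. The obstacle of Theorem 1.4 thus has no resonance in $U_{c,C}$ for $c$ small and $C$ large, which disproves the conjecture.

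## 2 Outline of how the main results are proved

The proof uses two ideas. The first has a counterpart in, and the second is adapted from, the analysis of Schwarz methods by Galkowski, Gong, Graham, Lafontaine and Spence [GGGLS].

1. A Cartesian complex scaling is dissipative. It absorbs waves with momentum in the scaled direction and leaves the other rays unchanged.
2. A power of an operator can be expanded over words, and words that no ray follows are negligible.

Here the scaling is applied to the obstacle itself, and one family of allowed words survives. That family is removed by the mechanism of Foucault's knife-edge test: the mirror at $p_1$ is centred at $p_2$, so a wave passing above the edge returns below it.

Heuristically, the second idea is not enough on its own. A wave may stay near $\Gamma$ for $\log\log|\lambda|$ periods, and over this time a resonant state grows faster than any power of $|\lambda|$. The scaling reduces the number of relevant periods to a constant.

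**Notation.** Let $P=-h^2\Delta/2$ with Dirichlet conditions, and set
$$U(t)=e^{-itP/h},\qquad \psi_h(E)=e^{-(E-1/2)^2/\sqrt h},\qquad K(t)=U(t)\psi_h(P).$$
Let $U_0$ be the free propagator and $\varphi_t$ the ray flow. *Negligible* means $O(h^\infty)$, uniformly in all parameters. Unmarked norms are $L^2$ norms or operator norms.

Fix an even $\chi\in C_c^\infty((-\frac32,\frac32))$ that equals 1 on $[-1,1]$ and is nonincreasing on $[0,\infty)$. Fix $\chi_*\in C_c^\infty(\Omega;[0,1])$ equal to 1 near $(-\frac12,0,0)$. The standard results that we use are collected in Appendix A.

### 2.1 The scaled propagator

**Lemma 2.1 (Complex scaling).** *Let $s_0=h^{9/10}$ and fix $t>0$. For small $h$ there are operators $K_s(t)$ on $L^2(\Omega)$, holomorphic in $\{|s|<s_0,\ \operatorname{Im}s>0\}$ and continuous on its closure, with $\|K_s(t)\|\le Ch^{-1}$, such that the following hold.*

*(i) For real $s$, $K_s(t)=V_sK(t)V_s^{-1}+O(h^\infty)$. Here $V_s$ is the unitary pull-back by a diffeomorphism $\Psi_s$ of $\overline\Omega$. We have $\Psi_s-\mathrm{id}=O(s_0)$ on bounded sets, and also in $C^\infty$ on compact subsets of $\Omega$.*

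*(ii) Fix $\varepsilon\in(0,\frac14)$. Suppose that $\lambda=h^{-1}-i\gamma$ is a resonance with $0\le\gamma\le\log(1/h)$, and let $s=i\varepsilon s_0$. Then there is $v$, independent of $t$, with $\|v\|=1$, $K_s(t)v=\kappa_tv$, $|\kappa_t|\ge e^{-t\gamma}/2$, and*
$$\|hD_zv\|+\|v\|_{L^2(|X|\ge4)}+\|(h^2\Delta+1)\chi_*v\|\le Ch^{1/24}.\tag{2.1}$$

### 2.2 Powers of the propagator near $\Gamma$

Let $\rho_\pm=((-\frac12,0,0),\pm e_1)$. The flow $\varphi_3$ exchanges these two points. We use three scales,
$$r_0=h^{1/48},\qquad r_1=h^{1/96},\qquad r_*=h^{9/20},$$
and the sets
$$\mathcal N_\pm=\{\rho:\ |\rho-\rho_\pm|\le\varepsilon_0,\ \ |\zeta|+\big||\Xi|^2-1\big|\le3r_0\}.$$
With $T$ the FBI transform (§A.1), let $M(t)=T\chi_*U(t)\chi_*T^*$.

**Lemma 2.2 (Thirty steps along $\Gamma$).** *Let $\varepsilon_0$ be sufficiently small and let $|t_j-3|\le h^{1/2}$. Let $q_j$ be functions with $|q_j|\le1$, supported in $\mathcal N_+$ for even $j$ and in $\mathcal N_-$ for odd $j$. Then*
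$$\|q_0M(t_1)q_1\cdots M(t_{30})q_{30}\|\le Ch^{1/768}.$$

### 2.3 Proof of Theorem 1.3 using Lemmas 2.1 and 2.2

Suppose that $\lambda=h^{-1}-i\gamma$ is a resonance with $\gamma\le c\log(1/h)$ and $h$ small, and take $v$ from Lemma 2.1. We write $O(h^{a-})$ for $O(h^{a-C(\varepsilon+c)})$, where $C$ is independent of $\varepsilon$ and $c$. In particular, $\kappa_t^{-1}=O(h^{0-})$.

*Step 1: passing from real to complex $s$.* Let $\mathcal W_s=B_nK_s(t_n)\cdots K_s(t_1)B_0$, with the $B_j$ uniformly bounded and independent of $s$. Seen from $i\varepsilon s_0$, the semicircle $|s|=s_0$ has harmonic measure at most $2\varepsilon$ in the half disc. The two-constants theorem therefore gives, for $a\ge0$,
$$\sup_{s\in[-s_0,s_0]}\|\mathcal W_s\|=O(h^a)\quad\Longrightarrow\quad\|\mathcal W_{i\varepsilon s_0}\|=O(h^{a-2\varepsilon(a+n)}).\tag{2.2}$$
From now on $s=i\varepsilon s_0$, unless stated otherwise. By (2.2), $\|K_s(t)\|=O(h^{0-})$.

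For real $s$, conjugation by $V_s$ moves the supports in Proposition A.1(a) by $o(1)$. Hence every product that is negligible by that proposition remains negligible when $K$ is replaced by $K_s$, first for real $s$ and then, by (2.2), for $s=i\varepsilon s_0$.

*Step 2: $v$ is small near $\rho_+$.* Choose cutoffs $b_{30},b_{29},\dots,b_0$, in this order. Each $b_j$ takes values in $[0,1]$, equals 1 near $\rho_+$ ($j$ even) or $\rho_-$ ($j$ odd), and is supported within $\varepsilon_0$ of that point. We require $b_{j+1}=1$ near $\varphi_{-3}(\operatorname{supp}b_j)$. Put
$$q_j=b_j\,\chi(|\zeta|/r_0)\,\chi((|\Xi|^2-1)/r_0),\qquad A_j=\chi_*T^*b_jT\chi_*,\qquad Q_j=\chi_*T^*q_jT\chi_*.$$
By (2.1), $\|(A_j-Q_j)v\|\le Ch^{1/24}/r_0=Ch^{1/48}$. By Step 1, $Q_jK_s(3)(I-A_{j+1})$ is negligible. Therefore
$$Q_jv=\kappa_3^{-1}Q_jK_s(3)Q_{j+1}v+O(h^{1/48-}).\tag{2.3}$$

The operator $K(3)$ is an average of unimodular multiples of $U(t)$ against a Gaussian probability measure in $t$, centred at 3 and of width $O(h^{3/4})$. Thus Lemma 2.2 bounds $Q_0K(3)Q_1\cdots K(3)Q_{30}$ by $Ch^{1/768}$.

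Each $Q_j$ is pseudodifferential, and each derivative of its symbol costs at most $r_0^{-1}$. For real $s$, the change-of-variables formula gives $V_s^{-1}Q_jV_s=Q_j+O(s_0r_0^{-1}+hr_0^{-2})$. The same bound on the product therefore holds with $K_s$ for real $s$. By (2.2) and (2.3),
$$\|A_0v\|=O(h^{1/768-}).\tag{2.4}$$

*Step 3: $v$ is small everywhere.* Let $\chi_0\in C_c^\infty(\mathbb R^d;[0,1])$ equal 1 on $\{|X|\le4\}$. Choose $t_0>0$ shorter than the time that $\Gamma$ spends in the interior of $\{b_0=1\}$ on each visit.

For some $n$, no unit-speed ray lies over $\operatorname{supp}\chi_0$ at times $0$ and $nt_0$ while avoiding that interior at all times $jt_0$, $0<j<n$. Otherwise a limit of such rays would be a bounded ray different from $\Gamma$, contrary to Theorem 1.2. By Step 1,
$$\chi_0K_s(t_0)\big((I-A_0)K_s(t_0)\big)^{n-1}\chi_0=O(h^\infty).$$
Substitute $v=A_0v+\kappa_{t_0}^{-1}(I-A_0)K_s(t_0)v$ repeatedly into $\chi_0v=\kappa_{t_0}^{-1}\chi_0K_s(t_0)v$. This gives
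$$\|\chi_0v\|\le O(h^{0-})\big(\|A_0v\|+\|(1-\chi_0)v\|\big)+O(h^\infty).$$
With (2.1) and (2.4), we obtain $1=\|v\|=O(h^{1/768-})$. This is impossible when $\varepsilon$, $c$ and $h$ are small. ∎

### 2.4 Other sources of the ingredients

The monotonicity of $Z\cdot\Xi$ along rays is that of [MRS]. Complex scaling up to a convex boundary is used in [SZ], and the scale $h^{2/3}$ that limits §4 is familiar from [BLR]. Estimate (2.2) is in the spirit of the semiclassical maximum principle of [TZ]. Gluing local models through forbidden itineraries also appears in [DV, BW]. Nearly tangent periodic orbits are studied in the physics literature in [PSSU].

## 3 Preliminary results for the obstacles: proof of Theorem 1.2

*Existence.* Put $X_\perp=(x,y,z')$. Choose a smooth $f(X_\perp)$ that equals $f_j$ near $p_j$, is positive on the rest of the path, and equals $|X_\perp|^2$ outside a compact set. Choose a smooth $a(X)$ that equals $a_j$ near $p_j$, is positive elsewhere, and equals 1 outside a compact set. Let $m$ be smooth and odd, positive on $(0,\infty)$, and equal to 1 on $[1,\infty)$. For large $H$ define
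$$\Phi_0=f+\int_0^{z_1}a\,m(z_1+H)\,dz_1,\qquad Z=(z_1+H)e_{z_1}+\epsilon\Big(\big(1-\chi(|X|/2)\big)X+(0,0,0,z')\Big).$$

The set $\{\Phi_0\le0\}$ is compact, and it meets the plane $z_1=-H$ in a large round ball. Moreover, $\Phi_0$ increases with $|z_1+H|$ along lines parallel to the $z_1$-axis. Hence this set and its complement are connected. The derivative $\partial_{z_1}\Phi_0$ vanishes only on that plane and at the $p_j$, so 0 is a regular value.

The first term of $Z$ contributes $(z_1+H)m(z_1+H)a\ge0$ to $Z\cdot\nabla\Phi_0$. The second term contributes a positive amount on the sphere $\{\Phi_0=0,\ z_1=-H\}$, and $O(\epsilon a_j)$ near $p_j$. For small $\epsilon$, therefore,
$$Z\cdot\nabla\Phi_0\ge c\operatorname{dist}(X,\{p_j\})^{2N}\quad\text{near }\{\Phi_0=0\}.$$
The remaining conditions on $Z$ are immediate.

Now let $\Phi$ be analytic on a large closed ball and close to $\Phi_0$ in $C^{2N+2}$, with the same $(2N+1)$-jets at the $p_j$. Such $\Phi$ exist, even polynomial ones, by Weierstrass approximation and Hermite interpolation. The last inequality persists, as does positivity along the path. The part of $\{\Phi\le0\}$ in the ball is therefore admissible, and it is isotopic to $\{\Phi_0\le0\}$.

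*Bounded rays.* The normals at the $p_j$ show that $\Gamma$ is a ray. A compact analytic boundary has no tangent line of infinite order. Rays are thus unique, depend continuously on their data, and consist locally of finitely many segments and gliding arcs [Hö, §24.3].

Reflection and gliding change $\Xi$ only by nonnegative multiples of $\nu$. By (A2), $Z\cdot\Xi$ is nondecreasing along rays, and if it is constant then the ray is a polygon with vertices among the $p_j$.

Consider a bounded polygon of this kind. An edge arriving at $p_4$ from $p_1$ or $p_2$ is reflected into $\{x<-1\}$ and escapes. By time reversal, no edge joins $p_4$ to $p_1$ or $p_2$. All edges therefore lie on the path, and the polygon is $\Gamma$.

For an arbitrary bounded ray, $Z\cdot\Xi$ is constant on its forward and backward limit rays, so these are $\Gamma$. Since $Z\cdot\Xi=0$ on $\Gamma$, monotonicity gives $Z\cdot\Xi\equiv0$ on the ray itself. Hence the ray is $\Gamma$. ∎

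## 4 A dissipativity result for the scaled operators and its consequences

### 4.1 Definition of the scaled operators

Let $\ell=h^{3/4}$, so that $s_0/\ell=h^{3/20}$. Let $\mathsf d$ be the distance to $\partial\Omega$. Fix a small $\varepsilon_1>0$ and put
$$w_j=(1+\mathsf d/\ell)^{-j}\chi(\mathsf d/\varepsilon_1).$$
Functions on $\partial\Omega$ are extended to be constant along normals. Let $\mu=Z\cdot\nu\ge0$ on $\partial\Omega$.

For $Y\in\partial\Omega$ and small complex $s$, the implicit function theorem gives $\beta(s,Y)=s\mu(Y)+O(s^2)$ such that $\Phi(Y+sZ(Y)-\beta\nu(Y))=0$. The function $\beta$ is holomorphic in $s$ and real for real $s$. Define
$$\Psi_s(X)=X+sZ(X)-\beta w_3\nu .$$
Then $\Psi_s$ maps $\partial\Omega$ into its complexification, and
$$D\Psi_s=I+3s\ell^{-1}\mu w_4\,\nu\otimes\nu+sF+s^2R_s,\qquad F=DZ-w_3D(\mu\nu)+O(\ell^3).\tag{4.1}$$
Here $R_s=O(\ell^{-1})$, and each $X$-derivative of $F$ or $R_s$ costs at most $\ell^{-1}$.

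Put $J=\det D\Psi_s$ and
$$G_s=(D\Psi_s^TD\Psi_s)^{-1},\qquad W_s=J^{-1/2}\nabla\cdot(G_s\nabla J^{1/2}),\qquad P_s=\tfrac{h^2}2\big(-\nabla\cdot G_s\nabla+W_s\big).$$
The operators $P_s$, $|s|\le s_0$, form a holomorphic family on $H^2\cap H^1_0(\Omega)$. For real $s$, the map $\Psi_s$ is a diffeomorphism of $\overline\Omega$, and $P_s=V_sPV_s^{-1}$ with $V_su=J^{1/2}u\circ\Psi_s$.

### 4.2 The energy estimate

**Lemma 4.1 (Dissipativity).** *Let $|s|\le s_0$, $\operatorname{Im}s\ge0$, $|E|\le1$, $v\in H^2\cap H_0^1$ and $f=(P_s-E)v$. For small $h$,*
$$\operatorname{Im}s\,\operatorname{Re}\!\int DZ\,h\nabla v\cdot h\nabla\bar v+\operatorname{Im}E\,\|v\|^2\le C\|f\|\|v\|+Ch^{21/20}\|v\|^2 .$$

*Proof.* Let $\mathcal E=\|v\|^2+\|f\|\|v\|$. Since $G_s=I+o(1)$ and $h^2W_s=o(1)$, we have $\|h\nabla v\|^2\le C\mathcal E$. Put
$$\mathcal D=3\ell^{-1}\!\int\mu w_4|h\partial_\nu v|^2,\qquad\mathcal D'=h^2\ell^{-3}\!\int\mu w_6|v|^2 .$$

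For $g(0)=0$ and any nonincreasing weight $\omega\ge0$, integration by parts and Cauchy–Schwarz give Hardy's inequality
$$\int_0^\infty(1+t)^{-4}|g'|^2\,\omega\,dt\ge\frac{25}4\int_0^\infty(1+t)^{-6}|g|^2\,\omega\,dt .$$
The volume element in normal coordinates is $1+O(\varepsilon_1)$, so $\mathcal D\ge18\mathcal D'$ when $\varepsilon_1$ is small.

The last two terms of $D\Psi_s$ in (4.1) are $O(s_0)$, and their first two $s$-derivatives are $O(1)$ and $O(\ell^{-1})$. Expanding $G_s$ and $\log J$ about the first two terms, we find that, for $|s|\le s_0$,
$$\partial_sG_s=-(6+o(1))\ell^{-1}\mu w_4\,\nu\otimes\nu-(F+F^T)+O(h^{3/20}),$$
$$\partial_sW_s=(30+o(1))\ell^{-3}\mu w_6+O(\ell^{-2}).$$
Both $G_s$ and $W_s$ are real for real $s$. Integrating from $\operatorname{Re}s$ to $s$ therefore gives
$$-\operatorname{Im}\langle P_sv,v\rangle\ge\operatorname{Im}s\,\Big(\tfrac17\mathcal D+\operatorname{Re}\!\int F\,h\nabla v\cdot h\nabla\bar v-Ch^{3/20}\mathcal E\Big).\tag{4.2}$$

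It remains to replace $F$ by $DZ$. Because $\mu\ge0$ is smooth on a closed manifold, $|\nabla\mu|\le C\sqrt\mu$. The error in this replacement is thus at most
$$C\!\int w_3\sqrt\mu\,|h\partial_\nu v||h\nabla v|+C\!\int\mu w_3|h\nabla v|^2+C\ell^3\mathcal E .$$
The first term is at most $\mathcal D/20+C\ell\mathcal E$, since $w_3^2\le w_4$.

For the second term, test the equation with $\mu w_3\bar v$ and use $|\nabla(\mu w_3)|\le C(\ell^{-1}\mu w_3+1)$. This gives
$$\int\mu w_3|h\nabla v|^2\le C\int\mu w_3|v|^2+Ch\mathcal E+C\|f\|\|v\| .$$
Splitting the integral on the right at $1+\mathsf d/\ell=h^{-1/20}$, we get
$$\int\mu w_3|v|^2\le h^{1/10}\mathcal D'+Ch^{3/20}\|v\|^2 .$$
All the multiples of $\mathcal D$ and $\mathcal D'$ are absorbed by $\mathcal D/7$ in (4.2). The result follows from $\langle P_sv,v\rangle=E\|v\|^2+\langle f,v\rangle$ and $s_0h^{3/20}=h^{21/20}$. ∎

### 4.3 Proof of Lemma 2.1

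By Lemma 4.1 and the method of continuity in $s$, we have $\|(P_s-E)^{-1}\|\le Ch^{-1}$ for $E\in ih+[\frac14,\frac34]$. Define
$$K_s(t)=\frac1{2\pi i}\int_{ih+[1/4,\,3/4]}e^{-itE/h}\psi_h(E)(P_s-E)^{-1}\,dE .$$
Consider the same integral with $P_s$ replaced by a number $E'$, where $-\sqrt h/2\le\operatorname{Im}E'\le0$. Extend the contour to the full line and shift it to $\operatorname{Im}E=-\sqrt h$. The value is
$$e^{-itE'/h}\psi_h(E')+O(h^\infty).\tag{4.3}$$
Part (i) follows from the spectral theorem.

For (ii), let $u\neq0$ be a resonant state. Thus $(\Delta+\lambda^2)u=0$, $u|_{\partial\Omega}=0$, and outside a ball $u$ is the outgoing free resolvent applied to a compactly supported function [DZ, §4.2].

The function $e^{\lambda\tau}u(X)$ is harmonic in $(X,\tau)$ and vanishes on an analytic boundary. By [MN], $u$ extends holomorphically to a complex neighbourhood, independent of $\lambda$, of any bounded part of $\overline\Omega$. The extension vanishes on the complexified boundary. The free resolvent kernel extends $u$ to a fixed complex cone near infinity.

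Thus $v=J^{1/2}u\circ\Psi_s$ is well defined for $s=i\varepsilon s_0$, vanishes on $\partial\Omega$, and satisfies $P_sv=Ev$ with $E=h^2\lambda^2/2$. It is nonzero because $\Psi_s(\Omega)$ is maximally totally real.

For large $X$ we have $Z\cdot X\ge c|X|^2$. The phase of the free kernel at $\Psi_s(X)$ then has imaginary part at least $(c\varepsilon h^{-1/10}-C\gamma)|X|$. Hence $v\in H^2$, and we normalise it so that $\|v\|=1$.

Since $\operatorname{Im}E=-\gamma h$ and $\psi_h(E)=1+o(1)$, formula (4.3) gives the assertion about $\kappa_t$. Lemma 4.1 with $f=0$, together with (A2), gives
$$\|hD_zv\|^2+\|h\nabla v\|^2_{L^2(|X|\ge3)}\le C\varepsilon^{-1}h^{1/10}\log(1/h)\le h^{1/12}.$$
Testing the equation with $\bar v$ times a cutoff supported in $|X|\ge3$ then bounds $\|v\|_{L^2(|X|\ge4)}$. Finally, the coefficients of $P_s-P$ are $O(s_0)$ on $\operatorname{supp}\chi_*$, which bounds the last term of (2.1). ∎

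## 5 Propagation along the trapped ray

For $\rho=(X,\Xi)$, let $r(\rho)=|y|+|\eta|$ and $L(\rho)=x\eta-y\xi$. Coordinates of a second point $\rho'$ are primed. For a large constant $C$, let
$$\mathcal B_\pm=\{|x+\tfrac12|\le\varepsilon_0,\ \ |\xi\mp1|+|y|+|\eta|+|z|+|\zeta|\le Cr_1\}.$$
Throughout this section, $|t-3|\le h^{1/2}$.

### 5.1 The step through $p_3$ and $p_4$

**Lemma 5.1 (Left step).** *For $\rho\in\mathcal N_-$ and $\rho'\in\mathcal N_+$, the kernel $M(t)(\rho',\rho)$ is negligible unless $\rho\in\mathcal B_-$, $\rho'\in\mathcal B_+$, and*
$$|y'-y-3\eta|+|\eta'-\eta|\le C\big(r_1\,r(\rho)+r_*\big).\tag{5.1}$$

*Proof.* The ray from $\rho$ has three transversal reflections, near $p_3,p_4,p_3$. By Proposition A.1(c), we may assume that $|\rho'-\varphi_t(\rho)|\le r_*$. The total change of $\zeta_1$ along the ray is then $O(r_0)$.

By (A1), $\partial_{z_1}\Phi\ge a_j/2$ near $p_j$, so each reflection increases $\zeta_1$ by at least $ca_j$. Hence $a_j=O(r_1^2)$ at all three reflection points.

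It follows that the $(x,y)$-coordinates of these points are within $O(r_1)$ of those of $p_3,p_4,p_3$, and that $|z|=O(r_1)$ at the second one. Since $|\nabla a_j|\le C\sqrt{a_j}$, the normals there are within $O(r_1)$ of the normals at the $p_j$. Therefore $\rho\in\mathcal B_-$ and $\rho'\in\mathcal B_+$.

Deleting the terms of $\Phi$ of order greater than $2N$ at $p_3$ and $p_4$ changes $\varphi_t(\rho)$ by $O(r_1^{2N})$. For the resulting mirrors, a ray that starts with $y=\eta=0$ is reflected into the plane $x=-1$, and it returns with $y=\eta=0$.

Both mirrors have zero curvature at $p_3$ and $p_4$. On $\mathcal B_-$, the derivative of the final $(y,\eta)$ with respect to the initial $(y,\eta)$ is thus $\begin{pmatrix}1&3\\0&1\end{pmatrix}+O(r_1)$. Integrating from $y=\eta=0$ gives (5.1). ∎

### 5.2 Model operators for $p_1$ and $p_2$

Write $(\xi,\eta)=\varrho(\cos\theta,\sin\theta)$ and $\kappa=\varrho/h$. The *fibres* of $v\in L^2(\mathbb R^d)$ are the functions $f(\theta)=\sum_n\hat f(n)e^{in\theta}$ obtained by fixing $(\varrho,\zeta)$ in its semiclassical Fourier transform. The angular momentum $L$ acts on fibres as $hD_\theta$, so $b:=n/\kappa$ corresponds to $L/\varrho$.

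The scattering operator of the cylinder $\{f_2\le0\}$ acts on fibres by
$$\mathsf S=e^{i\kappa\sin\theta}\,S(D_\theta)\,e^{-i\kappa\sin\theta},\qquad S(n)=-H^{(2)}_{|n|}(\kappa)/H^{(1)}_{|n|}(\kappa).$$

For the concave mirror, let $m_n=\int\chi(\sigma)e^{i\kappa\cos\sigma-in\sigma}d\sigma$. By stationary phase, for $|b|\le\frac14$,
$$m_n=\kappa^{-1/2}e^{i\kappa\psi(b)}a(b,\kappa),\qquad\psi(b)=\sqrt{1-b^2}+b\arcsin b,$$
where $a$ is an elliptic symbol of order 0. Define $\mathsf B$ on fibres by
$$(\mathsf Bf)(\theta+\pi)=-\chi(4\varrho-4)\sum_n\chi(8n/\kappa)\frac{m_n}{\overline{m_n}}\hat f(n)e^{in\theta}.$$

Both operators are contractions that commute with $U_0$. Their classical counterparts act by
$$(\theta_0,b_0)\overset{\mathsf S}\longmapsto(\theta_1,b_1)\overset{\mathsf B}\longmapsto(\pi+\theta_2,b_1)\overset{\mathsf S}\longmapsto(\pi+\theta_3,b_3),\tag{5.2}$$
where
$$\alpha_1=\arccos\min(\cos\theta_0-b_0,1),\qquad\theta_1=\theta_0+2\alpha_1,\qquad b_1=b_0+\cos\theta_1-\cos\theta_0,$$
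$$\theta_2=\theta_1-2\arcsin b_1,$$
$$\alpha_2=\arccos\min(\cos\theta_2+b_1,1),\qquad\theta_3=\theta_2-2\alpha_2,\qquad b_3=b_1+\cos\theta_2-\cos\theta_3 .$$

**Lemma 5.2 (Knife-edge inequality).** *For $(\theta_0,b_0)$ small, all the $\theta_j^2$ and $|b_j|$ are at most $C(\theta_0^2+|b_0|)$, and*
$$|b_0|\le C(\theta_0^2+\theta_3^2).$$

*Proof.* The first claim is immediate from the formulas. Let $r^2=\theta_1^2+2|b_1|$. Since $\cos\theta_0-b_0=\cos\theta_1-b_1$, we have $\alpha_1\le Cr$ and $|b_0|\le Cr^2$.

If $b_1\ge0$, then $\alpha_1=r+O(r^2)$, and so $\theta_0\le-r+O(r^2)$. If $b_1<0$, then $\alpha_2=r+O(r^2)$, and so $\theta_3\le-r+O(r^2)$. In either case $r^2\le C(\theta_0^2+\theta_3^2)$. ∎

### 5.3 Propagation of concentration

Let $R\ge\kappa^{-3/10}$ be small, and fix $0<\delta\le\frac1{40}$. We call a polynomially bounded family $f$ *$\delta$-concentrated at $(\theta_0,b_0)$ on the scale $R$* if

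- $f$ is negligible in $L^2(|\theta-\theta_0|>R\kappa^{-\delta})$, and
- $\hat f$ is negligible in $\ell^2(|n/\kappa-b_0|>R^2\kappa^{-\delta})$.

**Lemma 5.3 (Propagation of concentration).** *Suppose that $\theta_0^2+|b_0|\le R^2$ and that $f$ is $\delta$-concentrated at $(\theta_0,b_0)$. Then $\mathsf Sf$, $\mathsf{BS}f$ and $\mathsf{SBS}f$ are $4^{-7}\delta$-concentrated, on the same scale, at the corresponding points of (5.2).*

*Proof.* We use one consequence of integration by parts. Suppose that $A$ is supported in an interval of polynomial length, and that $|A^{(j)}|\le C_j\Lambda^j$ for all $j$, with $\Lambda^{\pm1}$ polynomially bounded. Then the Fourier transform of $A$ is negligible, with rapid decay, at frequencies greater than $\Lambda\kappa^{\delta/8}$.

The operator $\mathsf{SBS}$ has seven factors. We show that each one moves the centre as required and replaces $\delta$ by $\delta/4$. Note that $\kappa R^3\ge\kappa^{4\delta}$.

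*Multiplication by $e^{\pm i\kappa\sin\theta}$.* The current centre $(\theta_c,b_c)$ satisfies $|\sin\theta_c|\le CR$. Put
$$A(\theta)=\chi\Big(\frac{\theta-\theta_c}{R\kappa^{-\delta}}\Big)e^{\pm i\kappa(\sin\theta-\theta\cos\theta_c)} .$$
On the support, the first derivative of the phase is $O(\kappa^{1-\delta}R^2)$, the second is $O(\kappa R)$, and the higher ones are $O(\kappa)$. We can therefore take $\Lambda=\kappa^{1-\delta}R^2$. The centre moves to $(\theta_c,b_c\pm\cos\theta_c)$.

*The Fourier multipliers.* Consider the window $|n/\kappa-b_c|\le2R^2\kappa^{-\delta}$. Up to an arbitrarily large negative power of $\kappa$, the multiplier there is $ae^{i\vartheta}$, where
$$\partial_n^ja=O(\kappa^{-j/3}),\qquad\partial_n\vartheta=\alpha+O(R\kappa^{-\delta/2}),\qquad\partial_n^j\vartheta=O(\kappa^{-j/3})\quad(j\ge2).$$
For $S$, this follows from Lemma A.2 and the Hölder continuity of $\arccos$, with $\alpha=2\operatorname{sgn}(b_c)\arccos\min(|b_c|,1)$. For $\mathsf B$, it follows from the formula for $m_n$, with $\alpha=2\arcsin b_c$.

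Let $A(n)$ be $ae^{i(\vartheta-\alpha n)}$ multiplied by a cutoff to the window. We can take $\Lambda=R\kappa^{-\delta/2}$. By Poisson summation, the centre moves to $(\theta_c-\alpha,b_c)$. The operator $\mathsf B$ then adds $\pi$ to the angle. ∎

### 5.4 Comparison with the model

**Lemma 5.4 (Comparison).** *If $F$ is supported in $\mathcal B_+$ and $\|F\|\le1$, then*
$$U(t)\chi_*T^*F=U_0(t)\,\mathsf{SBS}\,T^*F+O_{L^2}(h^{1/768}).$$

*Proof.* Let $v_0=T^*F$, $v_1=U_0(1)\mathsf Sv_0$, $v_2=U_0(1)\mathsf Bv_1$ and $v_3=U_0(t-2)\mathsf Sv_2$. We identify families whose difference is negligible. We first construct a model solution $V(\tau)$ that passes through these four states.

*Step 1: the edge.* Let $U_c$ be the Dirichlet propagator outside $\{f_2\le0\}$, with wave operators $W_\pm$, so that $\mathsf S=W_+^*W_-$. By Proposition A.1(b), $U_c(1)v_0$ is a packet near $((\frac12,0,0),e_1)$.

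The backward free rays from $v_0$, and the forward free rays from $U_c(1)v_0$, move away from the cylinder. By Cook's method and nonstationary phase, $W_-v_0=v_0$ and $W_+U_c(1)v_0=U_c(1)v_0$. The intertwining property then gives $U_c(1)v_0=v_1$.

Once $v_2$ is known to be a packet near $((\frac12,0,0),-e_1)$, the same argument gives $U_c(t-2)v_2=v_3$. These two solutions define $V$ on $[0,1]$ and on $[2,t]$.

*Step 2: the mirror.* The operator $\mathsf B$ is a Fourier integral operator with phase $2\varrho\psi(L/\varrho)$, followed by a rotation through $\pi$. The $\varrho$-derivative of the phase is $2\sqrt{1-b^2}$, so $\mathsf B$ decreases the position along the direction of motion by this amount. Thus $\mathsf Bv_1$ is a packet near $((\frac32,0,0),-e_1)$, and $v_2$ is a packet as required in Step 1.

Let $f$ be a fibre of $v_1$, and let $|\phi|\le\frac12$. The contribution of this fibre to the trace of $v_1$ at $(x,y)=(\cos\phi,\sin\phi)$ is
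$$\int e^{i\kappa\cos(\phi-\theta)}f(\theta)\,d\theta=\sum_nm_n\hat f(n)e^{in\phi}.$$
The contribution for $\mathsf Bv_1$ is obtained by replacing $m_n$ by $\overline{m_n}$ and $f$ by $(\mathsf Bf)(\cdot+\pi)$. By the definition of $\mathsf B$, the two contributions cancel.

Hence $V(\tau)=U_0(\tau-1)(v_1+\mathsf Bv_1)$, for $1\le\tau\le2$, is a Dirichlet solution in $\{f_1>0\}$. In that domain it goes from $v_1$ to $v_2$.

*Step 3: the model solution stays collimated.* Apply Lemma 5.3 to the coherent states that make up $v_0$, with $R^2=Cr_1$. This gives $\|(hD\mp e_1)v_j\|\le Cr_1^{1/2}$, where $\pm e_1$ is the direction of motion. Outside the cylinder we have
$$\frac d{d\tau}\langle hDV,V\rangle=\frac12\int_{\{f_2=0\}}\nu\,|h\partial_\nu V|^2 .$$
By Proposition A.1(b), $V$ is negligible on the part of the cylinder where $\nu_y\le\frac12$. The $y$-component of the identity therefore gives $\iint|h\partial_\nu V|^2\le Cr_1^{1/2}$.

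The $x$-component and conservation of energy then give $\|(hD\mp e_1)V(\tau)\|^2\le Cr_1^{1/2}$. Together with the explicit formula on $[1,2]$, this shows that
$$\|hD_{y,z}V(\tau)\|\le Cr_1^{1/4},\qquad0\le\tau\le t .$$

*Step 4: return to $\Omega$.* Let $\sigma=r_1^{1/8}=h^{1/768}$ and $\chi_\sigma=\chi(|(y,z)|/\sigma)$. Then $h^{-1}\|[P,\chi_\sigma]V\|\le C\sigma$. Since $(1-\chi_\sigma)v_0$ is negligible, Duhamel's formula gives $\|(1-\chi_\sigma)V\|\le C\sigma$ at all times.

Near $p_2$, both $\partial\Omega$ and the cylinder are graphs over $(x,z)$, and they meet $\operatorname{supp}\chi_\sigma$ only in $|X|\le C\sqrt\sigma$. By (A1), the graphs differ by $O(|(x,z)|^{2N+1})$. Shift $y$ by their difference, cut off to a ball of radius $O(\sqrt\sigma)$. Near $p_1$, shift $x$ in the same way.

The resulting diffeomorphism is $\mathrm{id}+O_{C^2}(\sigma^{N-1})$, and $\sigma^{N-1}\le h^{10}$. It turns $\chi_\sigma V$ into a function that vanishes on $\partial\Omega$ and solves the Schrödinger equation up to $O_{L^2}(h\sigma)$. Duhamel's formula in $\Omega$ completes the proof. ∎

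### 5.5 The step through $p_1$ and $p_2$

**Lemma 5.5 (Right step).** *We have $1_{\mathcal B_-}M(t)1_{\mathcal B_+}=M^\flat+O(h^{1/768})$, where $\|M^\flat\|\le1$ and the following hold.*

*(a) The kernel $M^\flat(\rho',\rho)$ is negligible unless*
$$|L(\rho)|+|L(\rho')|\le C(\eta^2+\eta'^2+r_*).\tag{5.3}$$

*(b) For every fixed $C'$, $\ \|1_{|\eta|\le C'r_*}M^\flat1_{|\eta|\le C'r_*}\|\le Ch^{1/40}$.*

*Proof.* By Lemma 5.4, we may take $M^\flat=1_{\mathcal B_-}TU_0(t)\mathsf{SBS}\,T^*1_{\mathcal B_+}$.

(a) Let $(\theta_0,b_0)$ and $(\pi+\theta',b')$ be the values of $(\theta,b)$ at $\rho$ and $\rho'$. The fibres of the coherent states $\phi_\rho$ and $\phi_{\rho'}$ are negligible at distance greater than $h^{0.49}$ from these values, in both $\theta$ and $b$.

Put $R^2=\theta_0^2+|b_0|+r_*$. By Lemma 5.3, the kernel is negligible unless $\theta'=\theta_3+o(R)$ and $b'=b_3+o(R^2)$. In that case Lemma 5.2 gives
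$$|b_0|+|b'|\le CR^2,\qquad R^2\le C(\theta_0^2+\theta'^2+r_*)+o(R^2).$$
This implies (5.3).

(b) Let $F$ be supported in $\mathcal B_+\cap\{|\eta|\le C'r_*\}$, with $\|F\|\le1$, and let $f$ be a fibre of $T^*F$. We omit negligible terms. Then $f$ is supported in $|\theta|\le Cr_*$, so $|\hat f(n)|\le Cr_*^{1/2}\|f\|$, and
$$f=\sum_{|n|\le Cr_1\kappa}\hat f(n)g_n,\qquad g_n(\theta)=\chi(\kappa^{1/3}\theta)e^{in\theta}.$$

The terms with $|n|\le\kappa^{2/5}$ have total norm at most $C(\kappa^{2/5}r_*)^{1/2}\|f\|\le Ch^{1/40}\|f\|$.

If $|n|>\kappa^{2/5}$, then $g_n$ is $\frac1{40}$-concentrated at $(0,n/\kappa)$ on the scale $R=|n/\kappa|^{1/2}\ge\kappa^{-3/10}$. Lemma 5.2 gives $|\theta_3|\ge cR\gg r_*$. By Lemma 5.3, $\mathsf{SBS}g_n$ is negligible on $|\theta-\pi|\le Cr_*$.

If $F'$ is supported in $\mathcal B_-\cap\{|\eta|\le C'r_*\}$, then the fibres of $T^*F'$ are supported in this last interval. Pairing with them and integrating over $(\varrho,\zeta)$ proves (b). ∎

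## 6 Proof of Lemma 2.2 (ending the proof of Theorem 1.3)

All the factors are contractions, so we may discard $M(t_{30})q_{30}$. The remaining product has 29 steps, alternately left and right, and it begins and ends with a left step.

By Lemma 5.1, we may restrict every $q_j$ to $\mathcal B_\pm$. By Lemma 5.5, we may then replace each right step by $M^\flat$, at a cost of $O(h^{1/768})$. Finally, we restrict the kernels to the relations (5.1) and (5.3). This changes each factor negligibly, because all variables range over bounded sets.

The kernel of the resulting product is an integral over *allowed words* $(\rho^0,\dots,\rho^{29})$, listed in order of time. In such a word, each pair $(\rho^{2i},\rho^{2i+1})\in\mathcal B_-\times\mathcal B_+$ satisfies (5.1), and each pair $(\rho^{2i-1},\rho^{2i})$ satisfies (5.3).

For a left step $(\rho,\rho')$, relation (5.1) gives
$$L(\rho)=y-\tfrac12\eta+O(\varepsilon_0r(\rho)),\qquad L(\rho')=-y-\tfrac72\eta+O(\varepsilon_0r(\rho)+r_*).$$
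The two linear forms are independent. For small $\varepsilon_0$, therefore,
$$r(\rho)+r(\rho')\le C\big(|L(\rho)|+|L(\rho')|+r_*\big).$$
Applying (5.3) to the two neighbouring right steps, we obtain
$$r(\rho^j)\le C\Big(r_*+\max_{|i-j|\le2}r(\rho^i)^2\Big),\qquad2\le j\le27 .$$

Start from $r(\rho^j)\le Cr_1$ and apply this inequality six times. We find that
$$r(\rho^j)\le C(r_*+r_1^{64})\le C'r_*,\qquad12\le j\le17 .$$
We can thus insert $1_{|\eta|\le C'r_*}$ on both sides of the right step $(\rho^{13},\rho^{14})$ without changing the product. By Lemma 5.5(b), that factor then has norm $O(h^{1/40})$. The other factors have norm at most $1+o(1)$. ∎

## 7 Proof of Theorem 1.4

An *ordinary* ray comes from infinity in a direction $\omega$, has finitely many reflections and no tangencies, and leaves in a direction $\theta$. It is *nondegenerate* if, for fixed $\omega$, the outgoing direction is a local diffeomorphism of the impact parameter. Equivalently, its reflection points form a nondegenerate critical point on $(\partial\Omega)^m$ of
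$$\mathcal L=\omega\cdot X_1+\sum_i|X_{i+1}-X_i|-\theta\cdot X_m .$$

We use two known results. Both hold for odd $d$ and for boundaries without infinite-order tangencies.

1. A trapping obstacle has ordinary rays with arbitrarily large sojourn times [PS, Theorem 3.1].
2. For almost every $(\omega,\theta)$, every ray with these directions and with sojourn time $T$ satisfies $-T\in\operatorname{sing\,supp}s(\cdot,\theta,\omega)$. This is due to Stoyanov; see [PS, Theorem 2.2].

A nondegenerate ray persists for all nearby $(\omega,\theta)$. By the second result, it therefore suffices to find an admissible obstacle having nondegenerate ordinary rays with arbitrarily large sojourn times.

Fix a polynomial $\Phi$ as in §3. Let $\mathcal X$ be the closure, in the supremum norm on a complex neighbourhood of the ball used there, of the real polynomials that are $O(|X-p_j|^{2N+2})$ at each $p_j$. By §3, $\Phi+g$ defines a connected admissible obstacle for every $g$ in a small open ball of $\mathcal X$.

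Let $\mathcal G_n$ be the set of such $g$ for which there is a nondegenerate ordinary ray with sojourn time greater than $n$. This set is open, and we claim that it is dense.

Given $g$, take an ordinary ray with sojourn time greater than $n$. After moving it slightly, we may assume that none of its reflection points $X_i$ is one of the $p_j$. Choose a polynomial $q\in\mathcal X$ with $q=|X-X_i|^2+O(|X-X_i|^3)$ at every $X_i$.

For small $\tau$, the same polygon is an ordinary ray for $\Phi+g+\tau q$. Each $\nabla_{X_i}\mathcal L$ is a negative multiple of $\nu(X_i)$, so the Hessian of $\mathcal L$ on the boundary changes by $\tau$ times a positive definite matrix. The ray is thus nondegenerate for all small $\tau\neq0$, which proves the claim.

By Baire's theorem, $\bigcap_n\mathcal G_n\neq\emptyset$. ∎

## Appendix A: Recap of results from semiclassical analysis

### A.1 Coherent states and packets

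For $\rho=(X,\Xi)$, let
$$\phi_\rho(Y)=(\pi h)^{-d/4}e^{i\Xi\cdot(Y-X)/h-|Y-X|^2/2h},\qquad Tv(\rho)=(2\pi h)^{-d/2}\langle v,\phi_\rho\rangle .$$
Then $T:L^2(\mathbb R^d)\to L^2(\mathbb R^{2d})$ is an isometry. If $\partial^\alpha q=O(h^{-\delta|\alpha|})$ with $\delta<\frac12$, then $T^*qT$ is pseudodifferential with principal symbol $q$ [Zw, Chapter 13].

A *packet near $\rho$* is an $L^2$-bounded family $v$ such that $v-\operatorname{Op}_h(a)v$ is negligible in the Schwartz space, for some $a\in C_c^\infty$ supported in a small fixed neighbourhood of $\rho$.

### A.2 Propagation of singularities

**Proposition A.1.** *Let $\mathcal O$ be admissible, and let all times be bounded.*

*(a) Let each $B_j$ be either $A_j$ or $I-A_j$. Here $A_j$ is a pseudodifferential operator, compactly supported in $\Omega$, whose symbol is bounded in $C_c^\infty(T^*\Omega)$. The operators $B_0$ and $B_n$ may instead be functions in $C_c^\infty(\mathbb R^d)$, and $B_n$ is not of the form $I-A_n$. Suppose that no unit-speed ray meets the microsupports of $B_0,\dots,B_n$ at the successive times $0,t_1,t_1+t_2,\dots$. Then $B_nK(t_n)\cdots K(t_1)B_0$ is negligible.*

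*(b) Let $v$ be a packet near a point over $\Omega$ with $\Xi\ne0$. Then $U(t)v$ is negligible, with all derivatives up to the boundary, away from the positions at time $t$ of the rays issued from its microsupport. If these rays are then near a point over $\Omega$, then $U(t)v$ is a packet near that point. The same holds outside a circular cylinder, for rays that are not parallel to its axis.*

*(c) Suppose that the rays near a given one have only transversal reflections up to time $t$, and that they begin and end where $\chi_*=1$. Then, for their initial points $\rho$ and for any $\beta<\frac12$, the kernel $M(t)(\rho',\rho)$ is negligible unless $|\rho'-\varphi_t(\rho)|\le h^\beta$.*

Parts (a) and (b) are the Melrose–Sjöstrand theorem [MS], [Hö, Theorem 24.5.3]. It applies to the Schrödinger equation after one adds a variable dual to $h^{-1}$, as in [Le]. Part (c) is the standard construction of reflected Gaussian beams [Ra].

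### A.3 The scattering matrix of a disc

**Lemma A.2.** *For $\kappa/2\le n\le2\kappa$ and any $M$, we have $S(n)=ae^{i\vartheta}+O(\kappa^{-M})$, where $\vartheta$ is real and*
$$\partial_n^ja=O(\kappa^{-j/3}),\qquad\partial_n\vartheta=2\arccos\min(n/\kappa,1)+O(\kappa^{-1/3}),\qquad\partial_n^j\vartheta=O(\kappa^{-j/3})\quad(j\ge2).$$

*Proof.* Let $w(n,\kappa)$ be the Airy variable in the uniform expansion of Bessel functions [Ol, Chapter 11, §10]. It is smooth, homogeneous of degree $2/3$, and has the sign of $n-\kappa$. For $n\le\kappa$,
$$\tfrac23(-w)^{3/2}=\sqrt{\kappa^2-n^2}-n\arccos(n/\kappa).$$

Let $\mathcal A=\mathrm{Ai}-i\,\mathrm{Bi}$. The function $\mathcal A'/\mathcal A$ is a symbol of order $\frac12$ on $\mathbb R$, and its imaginary part is $-\sqrt{\max(-w,0)}+O(1)$.

The uniform expansion states that $H^{(1)}_n(\kappa)$ is a positive multiple of $\mathcal A(w)(a_M+O(\kappa^{-M}))$. Here $a_M=1+O(\kappa^{-1})$ is a finite sum of terms $n^{-2j}$ and $n^{-2j-4/3}(\mathcal A'/\mathcal A)(w)$, with coefficients that are smooth in $\kappa/n$.

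Take $a=-\overline{a_M}/a_M$ and $\vartheta=-2\arg\mathcal A(w)$. The bounds follow from $\partial_n^jw=O(\kappa^{2/3-j})$ and from the identity $\sqrt{-w}\,\partial_nw=\arccos(n/\kappa)$, valid for $n\le\kappa$. ∎
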